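\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\GG}{\mathbf G}\newcommand{\BB}{\mathbf B}
\newcommand{\cD}{\mathcal D}\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title[A Local Erd\H{o}s--Kac Theorem for Consecutive Integers]{A Local Erd\H{o}s--Kac Theorem\\ for any Number of Consecutive Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the joint distribution of the numbers of prime factors of $k$ consecutive integers, under logarithmic averaging. We show that, for every $k$, it is asymptotic in total variation to that of $k$ independent Poisson variables, provided that the Dirichlet $L$-functions have a common zero-free half-plane, as has recently been announced. This gives the logarithmically averaged form of a conjecture of Charamaras and Richter, which contains the logarithmically averaged Chowla conjecture.
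\end{abstract}
\maketitle

\section{Introduction}

The Erd\H{o}s--Kac theorem describes the number $\Omega(n)$ of prime factors of a typical integer, counted with multiplicity. If $n$ is uniform on $[1,X]$ and $L:=\log\log X$, then
\[
\frac{\Omega(n)-L}{\sqrt L}\overset{X\to\infty}{\longrightarrow}\mathcal N(0,1)
\]
in distribution. By work of Erd\H{o}s, Sathe and Selberg (see \cite[Chapter II.6]{Ten}), the law of $\Omega(n)$ is even within $o(1)$, in total variation, of the Poisson law $\pi(m):=e^{-L}L^m/m!$.

The first statement extends to consecutive integers, an observation going back to LeVeque \cite{LeV}. Sieve methods show that the primes up to a small power of $X$ act almost independently on $n+1,\dots,n+k$, and the few larger prime factors disappear after division by $\sqrt L$. For the second statement the large primes cannot be ignored. They might be correlated with each other, or with the exact numbers of small prime factors. Already the parity of $\Omega(n+1)+\dots+\Omega(n+k)$ is the subject of Chowla's conjecture.

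With logarithmic averaging, Tao \cite{Tao} proved Chowla's conjecture for two shifts, and Tao and Ter\"av\"ainen \cite{TT} for an odd number of shifts. Charamaras and Richter \cite{CR} showed that $a(\Omega(n))$ and $b(\Omega(n+1))$ are asymptotically uncorrelated for all bounded $a,b$, and conjectured that such independence persists for any number of shifts. More is now known for two shifts; see Wang and Yi \cite{WY}, the asymptotic formula of Tao and Ter\"av\"ainen \cite{TT2} for $\Omega(n)=\Omega(n+1)$ at almost all scales, and \cite{OAI2} for ordinary averages. To our knowledge, the conjecture has been open for every $k\ge3$, even with logarithmic averaging and the Generalized Riemann Hypothesis.

In this paper we treat all $k$. From now on, $\PP$ and $\E$ refer to an integer $n\le X$ chosen with probability proportional to $1/n$. We use the following statement:
\begin{equation}\label{Z}
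\text{for some $\sigma_0<1$, no Dirichlet $L$-function vanishes in $\Re s>\sigma_0$.}
\end{equation}
The recent preprint \cite{OAI1} gives \eqref{Z} with $\sigma_0=7/8$, and with it all our results are unconditional. We have not verified that proof, so we keep \eqref{Z} visible in the statements.

\begin{thm}\label{main}
Assume \eqref{Z}. For any fixed distinct nonnegative integers $h_1,\dots,h_k$, we have
\[
\sum_{m_1,\dots,m_k\ge0}\Big|\PP\big(\Omega(n+h_i)=m_i\text{ for all }i\le k\big)-\prod_{i\le k}\pi(m_i)\Big|\overset{X\to\infty}{\longrightarrow}0 .
\]
\end{thm}

Our proof needs the logarithmic weights and gives no rate of convergence. In particular, it yields no asymptotic formula for rare events such as $\Omega(n)=\Omega(n+1)=\Omega(n+2)$. It does give the logarithmic form of the Charamaras--Richter conjecture, for arbitrary test functions of $k$ variables.

\begin{cor}\label{cor1}
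Assume \eqref{Z}. Uniformly for $a:\Z^k\to\mathbb C$ with $|a|\le1$, we have
\[
\E\,a\big(\Omega(n+h_1),\dots,\Omega(n+h_k)\big)=\frac1{X^k}\sum_{n_1,\dots,n_k\le X}a\big(\Omega(n_1),\dots,\Omega(n_k)\big)+o(1).
\]
\end{cor}

\begin{cor}\label{cor2}
Assume \eqref{Z}. For $i\le k$, let $\tau_i$ be a uniquely ergodic continuous map of a compact metric space, with invariant measure $\mu_i$. For all points $x_i$ and continuous functions $F_i$, we have
\[
\E\prod_{i\le k}F_i\big(\tau_i^{\Omega(n+h_i)}x_i\big)\overset{X\to\infty}{\longrightarrow}\prod_{i\le k}\int F_i\,d\mu_i .
\]
\end{cor}

For the rotation on two points, this is the logarithmically averaged Chowla conjecture. Tao \cite{Tao2} reduced that case to Gowers uniformity in very short intervals. Such uniformity is known in almost all intervals of length $X^\eps$ \cite{MRT,MRTTZ}. For the $U^2$ norm, Walsh \cite{Wal} and Pilatte \cite{Pil} went further, and under the Generalized Riemann Hypothesis Walsh reached length $(\log X)^{A}$ with $A\to\infty$. We need small powers of $\log X$, and functions that are not multiplicative.

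\begin{prop}\label{unif}
Assume \eqref{Z}, and fix $s\ge1$ and $0<\theta<1$. Uniformly for $g:\Z\to\mathbb C$ with $|g|\le1$ and $(\log X)^\theta\le H\le\log X$, the function $f(n):=g(\Omega(n)+1)-g(\Omega(n))$ satisfies
\[
\E\,\|f(n+\cdot)\|_{U^{s+1}[H]}=o(1).
\]
\end{prop}

Several ideas in the proof come from earlier work. The graph of relations between local phases is from \cite{MRT}, and its nilpotent version from \cite{MRTTZ}. Lifting these relations and using zero-free regions for expansion are due to Walsh \cite{Wal}. Compensating for a large prime by a product of small ones comes from \cite{MR}, and comparing primes with products of two primes from \cite{TT}. We also use Tao's entropy decrement \cite{Tao} in the conditional form of \cite{TT}, and a conditioning argument in the spirit of \cite{RT}.

Section \ref{S2} collects facts on polynomial orbits. Section \ref{S3} bounds averages of dilates of nilsequences on fairly long intervals, and Section \ref{S4} passes to short intervals and proves Proposition \ref{unif}. Section \ref{S5} contains two entropy estimates, from which Theorem \ref{main} follows. Throughout, objects may depend on $X$ unless they are called fixed.

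\section{Polynomial orbits}\label{S2}

Let $G/\Gamma$ be a nilmanifold, with $G$ connected and simply connected. It has degree $s$ if its Lie algebra carries a rational filtration $\g=\g_0=\g_1\supseteq\dots\supseteq\g_{s+1}=0$. A \emph{polynomial} is a map $a:\R^r\to G$ with $\log a(v)=\sum_\alpha\xi_\alpha v^\alpha$ and $\xi_\alpha\in\g_{|\alpha|}$. Polynomials form a group. Coefficients, denominators and heights refer to a fixed rational basis adapted to the lower central series $\g=\g^{(1)}\supseteq\g^{(2)}\supseteq\cdots$.

We write $\GG$ for the group of one-variable polynomials for the filtration $\g_j=\g^{(\lceil j/s\rceil)}$, $j\ge1$. It contains the original one-variable polynomials and is preserved by all automorphisms of $G$. Every polynomial and filtration below has degree at most $s^2$. By considering the coefficients of top degree, one sees that, for a large constant $C$,
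\begin{equation}\label{const}
\begin{gathered}
\text{a rational polynomial with denominator $q$ and oscillation at most $R$}\\
\text{on a cube of side greater than $CqR$ is constant.}
\end{gathered}
\end{equation}

A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subseteq\Z$. We call $a$ \emph{$R$-generic} on a cube $B$ if there are no $\eta$ with $0<|\eta|\le R$ and $\gamma\in\Z[v]$ such that $\eta\circ a-\gamma$ has oscillation at most $R$ on $B$. We say \emph{generic} if this holds with some $R\to\infty$. Genericity is preserved on passing to a subcube of proportional size, a residue class of bounded modulus, or a fixed commensurable lattice. We quote the following from Green and Tao \cite[Theorem 8.6 and erratum]{GT1}.

\begin{lem}\label{leib}
Given $G/\Gamma$, a Lipschitz function $F$ on it, $r$ and $\delta>0$, there is $R$ with the following property. If $a$ is $R$-generic on a cube $B$ of side at least $R$, the average of $F(a(v)\Gamma)$ over $B\cap\Z^r$ is within $\delta$ of $\int F$.
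\end{lem}

\begin{lem}\label{desc}
Fix $G/\Gamma,F,R,\delta$. If $a$ is not $R$-generic on a large cube $B$, then $a=\eps a'\gamma$, where the polynomial $\eps$ is bounded on $B$, the polynomial $\gamma$ has bounded denominator, and $a'$ takes values in the kernel of a bounded nonzero horizontal character. After cutting $B$ into boundedly many subcubes and residue classes, $F(a(v)\Gamma)$ is within $\delta$ of $F'(a'(v)\Gamma')$, with $(G'/\Gamma',F')$ from a fixed finite list of smaller dimension and the same degree.
\end{lem}

\begin{proof}
Write $\eta\circ a=\eps_0+\gamma_0$ with $\gamma_0\in\Z[v]$ and $\eps_0$ bounded on $B$. Let $j$ be maximal with $\eta(\g_j)\ne0$, and take a rational $\xi\in\g_j$ with $\eta(\xi)=1$. By \eqref{const}, applied to top coefficients, $\eps_0$ and $\gamma_0$ have degree at most $j$. Put $\eps=\exp(\eps_0\xi)$ and $\gamma=\exp(\gamma_0\xi)$. Then $\eps$ is almost constant on small subcubes, and $\gamma(v)\Gamma$ has bounded period. We take $F'(y)=F(\eps_1y\gamma_1\Gamma)$ and $\Gamma'=G'\cap\gamma_1\Gamma\gamma_1^{-1}$, with $\eps_1,\gamma_1$ from finite sets.
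\end{proof}

\begin{lem}\label{restr}
Fix $G/\Gamma,F,r,\delta$, and let $B$ have side $N$, where $N/P^{2s^2}\to\infty$. For every polynomial $a$, all but $O(1)$ primes $q\le P$ have the following property. The average of $F(a(v)\Gamma)$ over any residue class modulo $q$ in $B\cap\Z^r$ is within $\delta$ of its average over $B\cap\Z^r$.
\end{lem}

\begin{proof}
We induct on $\dim G$. Take $R$ from Lemma \ref{leib} for $\delta/2$. If $a$ is not $R$-generic, we apply Lemma \ref{desc} and exclude the primes dividing its modulus. Otherwise, an exceptional $q$ gives some $0<|\eta|\le R$ and $\gamma\in q^{-s^2}\Z[v]$ such that $\eta\circ a-\gamma$ has oscillation at most $R$. If two primes gave the same $\eta$, their polynomials $\gamma$ would differ by a constant, by \eqref{const}. The nonconstant coefficients of $\gamma$ would then be integers, contrary to genericity.
\end{proof}

We call $(G,F)$ \emph{primitive} if $G$ is trivial, or if its centre is one-dimensional and acts on $F$ by a nontrivial character. The next lemma is a version of an argument from \cite{MRTTZ}.

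\begin{lem}\label{rigid}
Let $(G,F)$ be primitive and $\delta>0$. There is $C$ with the following property. Suppose that $a,b\in\GG$ are $C$-generic on an interval $I$ of length at least $C$, and that the average of $F(a(n)\Gamma)\overline{F(b(n)\Gamma)}$ over $I$ has modulus at least $\delta$. Then
\[
a=\eps\,\Phi(b)\,\gamma,
\]
where $\eps\in\GG$ satisfies $|\log\eps|\le C$ on $I$, $\Phi$ is a rational automorphism of height at most $C$, and $\gamma\in\GG$ has denominator at most $C$.
\end{lem}

\begin{proof}
Take counterexamples with $C\to\infty$. Along a subsequence, repeated use of Lemma \ref{desc} gives $(a,b)=(\eps_1,\eps_2)(a',b')(\gamma_1,\gamma_2)$. Here $\eps_i$ is bounded, $\gamma_i$ has bounded denominator, and $(a',b')$ is generic in a fixed connected rational subgroup $G'\le G\times G$.

Both projections of $G'$ are onto, since a proper connected rational subgroup lies in the kernel of a nonzero horizontal character. Hence $\{y:(y,1)\in G'\}$ is a connected normal subgroup of $G$. If it is nontrivial, it contains the centre. Lemma \ref{leib}, applied on short subintervals and residue classes, then shows that the average tends to zero. The same holds for the other factor. So $G'$ is the graph of a rational automorphism, $a'=\Phi(b')$, and $a=\eps_1\Phi(\eps_2^{-1})\Phi(b)\Phi(\gamma_2^{-1})\gamma_1$. This is a contradiction.
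\end{proof}

\section{Dilation estimates}\label{S3}

Fix $s$. A \emph{local nilsequence of length $H$} is a function $\psi$ of the following kind. There are a fixed $G/\Gamma$ of degree $s$, a fixed Lipschitz $F$, and a partition of $(0,\infty)$ into intervals $I$ of length at least $H$, such that $\psi(n)=b_IF(a_I(n)\Gamma)$ on $I$, with $|b_I|\le1$ and $a_I$ a polynomial. Put
\[
K:=\lfloor(\log X)^{30}\rfloor,\qquad\lambda:=(\log X)^{-10},\qquad Z:=\exp((\log X)^5).
\]

\begin{prop}\label{long}
Let $P\le(\log X)^{O(1)}$, and let $\cD\subseteq[P,e^2P]$ consist of $K$ pairwise coprime integers with no prime factor below $\log X$. Let $|c_d|\le1$, and let $\rho$ be a fixed bounded probability density. Suppose that, uniformly for $|t|\le Z$ and characters $\chi$ of modulus $O(Z)$,
\begin{equation}\label{symb}
\frac1K\sum_{d\in\cD}(d/P)^{it}=\int e^{itu}\rho(u)\,du+O(\lambda),\qquad\frac1K\sum_{d\in\cD}c_d\chi(d)d^{it}=o(1).
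\end{equation}
Set $\cT\psi(n):=K^{-1}\sum_dc_d\psi(dn)$. If $\psi$ is a local nilsequence of length $H$ and $H/P^{100s^2}\to\infty$, then $\E|\cT\psi|^2=o(1)$.
\end{prop}

We begin with some reductions. By a dyadic decomposition, it suffices to show that $\sum_n|\cT\psi(n)|^2/n=o(1)$ when $\psi$ is supported in $(Y,2Y]$, with $\exp(\sqrt{\log X})\le Y\le X^2$. Choose $w\to0$ with $wY=o(H)$ and $wY/P^{100s^2}\to\infty$. Let $\cV$ be the set of integers $x$ for which the window $I_x:=(e^{xw},e^{(x+1)w}]$ lies in $(Y,2Y]$. Discarding a proportion $o(1)$ of the windows, we may assume that $\psi=b_xF(a_x(\cdot)\Gamma)$ on $I_x$.

We induct on $\dim G$. We approximate $F$ by a finite sum of functions with central characters, and factor out the connected kernel of each character. This reduces us to primitive $(G,F)$. For fixed $R$, the windows on which $a_x$ is not $R$-generic contribute $o(1)$, by Lemma \ref{desc} and induction. Indeed, for $n$ in a given residue class, a congruence condition on $dn$ is a bounded combination of characters of $d$, and these can be absorbed into $c_d$. We may therefore assume that $a_x$ is $R$-generic on $I_x$ whenever $b_x\ne0$, where $R\to\infty$ slowly. Multiplying $a_x$ on the right by a polynomial that maps $\Z$ into $\Gamma$, we also make its coefficients bounded.

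For each $x$ and $0<|\eta|\le R$, consider the $\gamma\in t\Q[t]$ of denominator at most $(e^2P)^{36s^2}$ such that $\eta\circ a_x-\gamma$ has oscillation at most $R$ on $I_x$. By \eqref{const} there is at most one, and it is not integral. Let $E(x)$ be the set of $d\in\cD$ sharing a factor with one of these denominators. Then $|E(x)|\le\log X$. If $N$ is a product of at most $36$ elements of $\cD\setminus E(x)$, then
\begin{equation}\label{irr}
\eta\circ a_x-\gamma\text{ has oscillation}>R\text{ on }I_x\qquad(0<|\eta|\le R,\ \gamma\in N^{-s^2}\Z[t]).
\end{equation}
In particular, $a_x(d\,\cdot)$ is $R$-generic on $I_x/d$ for $d\notin E(x)$.

Put $k_d:=\lfloor(\log d)/w\rfloor$. An \emph{edge} $e=(x,d,d',\iota)$, with \emph{labels} $d,d'\in\cD$ and $\iota\in\{-1,0,1\}$, goes from $x$ to $x'=x-k_d+k_{d'}+\iota$. We require $x,x'\in\cV$ and $b_xb_{x'}\ne0$. The \emph{mass} of a set of edges is its cardinality divided by $3K^2|\cV|$. With $J_e:=(I_x/d)\cap(I_{x'}/d')$, we have
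\begin{equation}\label{expand}
\sum_n\frac{|\cT\psi(n)|^2}n=\frac1{K^2}\sum_ec_d\overline{c_{d'}}b_x\overline{b_{x'}}C_e,\qquad
C_e:=\sum_{n\in J_e}\frac{F(a_x(dn)\Gamma)\overline{F(a_{x'}(d'n)\Gamma)}}n .
\end{equation}
Since $C_e\ll w\asymp1/|\cV|$, a set of edges contributes at most a constant times its mass. We discard the edges with $d=d'$, $d\in E(x)$ or $d'\in E(x')$, which have mass $o(1)$.

Fix a small $\delta>0$, and let $C_1$ be large in terms of $\delta$. We call $e$ \emph{linked} if
\begin{equation}\label{link}
a_x(dt)=\eps(t)\,\Phi(a_{x'}(d't))\,\gamma(t),
\end{equation}
with the bounds of Lemma \ref{rigid} for the constant $C_1$ on $I_x/d$, or if this holds for the reversed edge. We choose one relation for each linked edge, using the inverse relation for its reverse.

Let $\BB:=\{\beta\in\GG:\beta(0)=1\}$, an affine space over $\Q$. To \eqref{link} we attach the invertible polynomial map $A_e:\BB\to\BB$ given by
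\begin{equation}\label{Ae}
(A_e\beta)(dt)=\gamma(t)^{-1}\,\Phi(\beta(d't))\,\gamma(0).
\end{equation}
The reversed edge gives $A_e^{-1}$. For any points $\beta_x\in\BB(\Q)$, put
\[
\tilde a_x(u,\nu):=a_x(u)\beta_x(u)\beta_x(\nu)^{-1}\qquad(u\in\R,\ \nu\in\Z).
\]
Then $\tilde a_x(u,\nu)\Gamma$ is periodic in $\nu$, with a period $Q_x$ bounded polynomially in the height of $\beta_x$. Let $\tilde C_e$ be the integral of $F(\tilde a_x(du,d\nu)\Gamma)\overline{F(\tilde a_{x'}(d'u,d'\nu)\Gamma)}$ over $J_e\times\widehat\Z$, against $du\,d\nu/u$. The aim is to replace $C_e$ by $\tilde C_e$, because \eqref{symb} controls $\cT$ once $u$ and $\nu$ are independent variables.

\begin{lem}\label{compare}
Let $X$ be large. If $e$ is not linked, then $C_e,\tilde C_e\ll\delta w$. If $e$ is linked and $\beta_x=A_e\beta_{x'}$, then $C_e-\tilde C_e\ll\delta w$. The implied constants depend only on $F$.
\end{lem}

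\begin{proof}
We may assume that $|J_e|\ge\delta|I_x|/d$. Consider the elements $b_N(n):=\tilde a_x(dn/N,dn)$ and $b_N'(n):=\tilde a_{x'}(d'n/N,d'n)$ of $\GG$ on $NJ_e$. Up to normalization and an error $o(1)$, their correlation is $C_e$ for $N=1$. It tends to $\tilde C_e$ as $N\to\infty$ with $N-1$ sufficiently divisible.

For such $N$, the polynomial $b_N(Nt)$ equals $a_x(dt)$ times a polynomial whose coefficients are multiples of any prescribed integer, and likewise for $b'_N$. So $b_N$ and $b'_N$ are generic, uniformly in $N$ and in the $\beta$'s. If their correlation is at least $\delta$, we apply Lemma \ref{rigid} and substitute $n=Nt$. This shows that $e$ is linked, and proves the first claim.

In the second case, \eqref{link} and \eqref{Ae} give $b_N(n)=\eps(n/N)\Phi(b_N'(n))\gamma(n)$. On a short subinterval and a residue class of bounded modulus, the summand is thus close to $F(\eps_1\Phi(y)\gamma_1\Gamma)\overline{F(y\Gamma)}$ at $y=b'_N(n)$, with $\eps_1,\gamma_1$ independent of $N$. This function of $y$ is invariant under a subgroup of $\Gamma$ of bounded index. By Lemma \ref{leib}, the correlation is independent of $N$ up to $o(1)$.
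\end{proof}

A \emph{path} will always consist of linked edges. Its \emph{ratio} $r$ is the product of the quotients $d'/d$. Composing along a path from $x$ to $y$ gives a relation and a map of the form
\begin{equation}\label{path}
a_x(t)=\eps(t)\Phi(a_y(rt))\gamma(t),\qquad(A\beta)(t)=\gamma(t)^{-1}\Phi(\beta(rt))\gamma(0).
\end{equation}

\begin{lem}\label{flat}
A closed path at $x$ with at most $18$ edges, ratio $1$, and no label in $E(x)$ has $A=\mathrm{id}$.
\end{lem}

\begin{proof}
Let $N$ be the product of the labels. In \eqref{path}, $\eps$ is bounded on $I_x$ and $\Phi$ has bounded height. The denominator of $\gamma(0)$ is bounded, and that of $\gamma$ divides a bounded multiple of $N^{s^2}$. For $c\in G$ of bounded height, we may replace $(\eps,\Phi,\gamma)$ by $(\eps c,c^{-1}\Phi(\cdot)c,c^{-1}\gamma)$. This preserves these properties, the relation, and $A$.

Suppose that $\eps,\gamma$ are trivial and $\Phi$ is the identity modulo $G^{(i)}$, as holds for $i=1$. Then $\xi(y):=\Phi(y)y^{-1}$ is a homomorphism $G\to G^{(i)}/G^{(i+1)}$ of bounded height, and $\eps+\xi\circ a_x+\gamma=0$ in that group. After clearing bounded denominators, \eqref{irr} forces $\xi=0$. By \eqref{const}, $\gamma=-\eps$ is then a constant of bounded height modulo $G^{(i+1)}$. Taking for $c$ a lift of this constant, we pass from $i$ to $i+1$. In the end $\Phi=\mathrm{id}$ and $\gamma=1$.
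\end{proof}

\begin{lem}\label{label}
There are $O_\delta(1)$ pairs $(U,V)$ of subsets of $\cV$, with the sets $U$ disjoint, having the following properties. The linked edges that do not go from $U$ to $V$ for any pair have mass $O(\delta)$. For each pair there are $\beta_x\in\BB(\Q)$, $x\in U\cup V$, of height $\exp(O((\log X)^4))$, such that $\beta_x=A_e\beta_{x'}$ for all linked edges from $U$ to $V$ outside a set of mass $o(1)$.
\end{lem}

\begin{proof}
\emph{Step 1: the pairs.} Give $\cV$ the uniform probability measure $\mu$. Let $M\phi(x):=(3K^2)^{-1}\sum\phi(x')$, summed over the linked edges from $x$. This is a symmetric operator, and we claim that
\begin{equation}\label{mix}
M\phi\le C\|\phi\|_1+M_1\phi\quad(\phi\ge0),\qquad\|M_1\|_{2\to2}\ll\lambda,
\end{equation}
with $C$ independent of $\delta$. Take a smooth compactly supported $\kappa\ge\mathbf 1_{[-2,2]}$. The matrix of $M$ is at most $K^{-2}\sum_{d,d'}\kappa(x'-x-w^{-1}\log(d'/d))$. If $\log(d/P)$ and $\log(d'/P)$ are given the density $\rho$ instead, this becomes $O(w)$. By Poisson summation and \eqref{symb}, the difference is a convolution with symbol $O(\lambda)$. This proves \eqref{mix}.

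For $d_0\in\cD$, let $v_{d_0}(x)$ be the number of linked edges $(x,d,d_0,\iota)$ divided by $3K$. We view $v(x)$ as a vector in $\R^{\cD}$ with the normalized inner product. The operator $\Sigma:=\int v\otimes v\,d\mu$ has trace at most $1$. For unit vectors $u$, Cauchy--Schwarz and \eqref{mix} give
\[
\langle Mv(x),u\rangle^2\le C\langle\Sigma u,u\rangle+\|M_1(v\otimes v)(x)\|_{\mathrm{HS}}.
\]
The last term is $o(1)$ outside a set of measure $o(1)$, which we discard. So $Mv(x)$ is within $O(\delta^6)$ of the span of the eigenvectors of $\Sigma$ with eigenvalue at least $\delta^{12}$. This span has dimension at most $\delta^{-12}$.

We also discard the $x$ with $M^21(x)<\delta^2$. The linked edges from them have mass at most $2\delta$, as one sees by separating those with $M1(x')<\delta$. We cut the remaining vertices into $O_\delta(1)$ cells $U_0$ on which $Mv$ has diameter at most $\delta^5$. At a further cost $\delta$ we assume $\mu(U_0)\gg_\delta1$. Put
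\[
V:=\{x:M1_{U_0}(x)\ge\delta\mu(U_0)\},\qquad U:=\{x\in U_0:M1_V(x)\ge\delta\}.
\]
The linked edges from $U_0$ that do not go from $U$ to $V$ have mass at most $2\delta\mu(U_0)$. This proves the first claim.

Fix a cell and $x_0\in U_0$. The mean of $Mv_{d_0}(x_0)$ over $d_0$ is $M^21(x_0)\ge\delta^2$. Hence $Mv_{d_0}(x_0)\ge\delta^2/2$ for at least $\delta^2K/2$ values of $d_0$. By the diameter bound and Markov's inequality, at least $\delta^2K/4$ of these satisfy $Mv_{d_0}\ge\delta^2/4$ on all but a proportion $\delta^2$ of $U_0$. For such $d_0$ we apply \eqref{mix} to the exceptional part of $U_0$, and then use the definition of $U$. We find $\tau\gg_\delta1$ such that
\begin{equation}\label{access}
M^2v_{d_0}\ge\tau\text{ on }V,\qquad M^3v_{d_0}\ge\tau\text{ on }U,
\end{equation}
outside a set of measure $O_\delta(\lambda^2)$.

\emph{Step 2: solutions modulo primes.} Choose a prime $\ell\mid d_0$. An edge without the label $d_0$ induces a bijection of $\BB(\mathbb F_\ell)$. An edge $(x,d,d_0,\iota)$ induces a \emph{constant} map, by \eqref{Ae}, because $\beta(d_0t)\equiv1\pmod\ell$.

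An \emph{access path} from $x$ consists of two edges (three if $x\in U\setminus V$), followed by an edge with second label $d_0$. If $d_0$ occurs nowhere else in it, its map is constant modulo $\ell$, and we call this constant its \emph{value}. By \eqref{access}, a proportion at least $\tau$ of all label sequences give access paths.

A \emph{test} is a path consisting of a reversed access path, at most one middle edge $e$, and an access path. It has at most $9$ edges. Its ratio and final vertex are determined by its initial vertex $y$, the $\iota$'s and its other labels, because the two occurrences of $d_0$ cancel. We call it \emph{good} if the following hold:
\begin{itemize}
\item none of its labels lies in $E(y)$, and no other label equals $d_0$;
\item replacing $d_0$ by some $d_1\notin E(y)\cup\{d_0\}$ again gives a path.
\end{itemize}
By Lemma \ref{flat}, a good test has the same map as its replacement, so this map is $\ell$-integral. If $A',A''$ are the maps of its two access paths, then $A_eA''=A'A_{\mathrm{test}}$. Reducing modulo $\ell$, we see that $A_e$ sends the second value to the first. If there is no middle edge, the two values are equal.

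Once $y$, the $\iota$'s and the other labels are given, at most $\log X+1$ values of $d_0$ give a path with no replacement. So, on average over $d_0$, bad tests form a proportion $O((\log X)/K)$ of all choices of these data. We may thus assume the bound $O_\delta((\log X)/K)$ for $\gg_\delta K$ of the $d_0$ satisfying \eqref{access}.

Take such a $d_0$. Outside a set of vertices of measure $O_\delta(\lambda^2)$, nine tenths of the pairs of access paths form good tests. Then one value $\beta_x^{(\ell)}$ is taken by nine tenths of the access paths from $x$. If an edge between two such vertices carries $d_0$, or violates $\beta_x^{(\ell)}=A_e\beta_{x'}^{(\ell)}$, then most tests through it are bad. These edges therefore have mass $O_\delta(\lambda^2)$.

We do this for $m:=\lceil(\log X)^5\rceil$ values of $d_0$, and delete all exceptions. Only mass $o(1)$ is lost. The remaining linked edges between $U$ and $V$ form a graph whose equations are soluble modulo $m$ distinct primes.

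\emph{Step 3: a rational solution.} In this graph, grow a ball until one more step increases its number of edges by a factor at most $1+(\log X)^{-1/2}$. Remove the ball and repeat. After deleting mass $o(1)$, we obtain components of radius $O((\log X)^{3/2})$.

Suppose that all closed paths in a component have ratio $1$. Then it has no subgraph of minimum degree $K^{3/2}$. Indeed, for $j=\lceil\log X\rceil$ such a subgraph would contain $(K^{3/2}/2)^j$ paths of length $j$ with distinct labels from one vertex. Each ratio occurs at most $3^j(j!)^2$ times, and different ratios lead to different vertices, contrary to $|\cV|\le X^2$. So these components have total mass $O(K^{-1/2})$. We put $\beta_x=1$ there and at all deleted vertices.

In any other component, choose a breadth-first spanning tree. Each $\gamma$ in \eqref{link} has height $X^{O(1)}$, since the $a_x$ have bounded coefficients. By nilpotency, the data in \eqref{path} for a path of length $O((\log X)^{3/2})$ have height $\exp(O((\log X)^4))$. Some fundamental cycle at the root has ratio $r\ne1$. Let $A$ be its map, and put $\Psi:=\gamma(0)^{-1}\Phi(\cdot)\gamma(0)$.

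The equation $A\beta=\beta$ is triangular for the lower central series. Its diagonal blocks are induced by $1-r^j\Psi$, with $1\le j\le s^2$. They are invertible, since $\Psi^{\pm1}$ are integral at all primes above $\log X$, whereas $r$ is not a unit at one of them. So there is a unique solution $\beta\in\BB(\Q)$, and its height is $\exp(O((\log X)^4))$. It is also the unique solution modulo all but $O((\log X)^4)$ of our $m$ primes.

The map $A'$ of any other fundamental cycle therefore satisfies $A'\beta\equiv\beta$ modulo at least $m/2$ primes. By the height bound, $A'\beta=\beta$. Transporting $\beta$ along the tree completes the proof.
\end{proof}

\subsection*{Proof of Proposition \ref{long}}
For each pair $(U,V)$, put $\tilde\psi_U(u,\nu):=b_xF(\tilde a_x(u,\nu)\Gamma)$ for $u\in I_x$, $x\in U$, and zero elsewhere. Define $\tilde\psi_V$ in the same way, and let $\cT$ dilate both variables. By \eqref{expand} and Lemmas \ref{compare} and \ref{label},
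\[
\sum_n\frac{|\cT\psi(n)|^2}n=\sum_{(U,V)}\langle\cT\tilde\psi_U,\cT\tilde\psi_V\rangle+O(\delta)+o(1),
\]
with inner products in $L^2(\R_+\times\widehat\Z,du\,d\nu/u)$. It remains to show that $\|\cT\tilde\psi_U\|=o(1)$.

In the term of $\cT$ indexed by $d$, we keep only the additive frequencies in $\nu$ whose denominator is coprime to $d$. This is a conditional expectation, and it changes nothing on $I_x$ unless $(d,Q_x)>1$. That happens for $O((\log X)^4)=o(K)$ values of $d$, so the error is $o(1)$.

The modified operator preserves the space of frequencies of each exact denominator $q$. There it acts as a convolution on $\R_+\times(\Z/q\Z)^\times$, with symbol $K^{-1}\sum_dc_d\chi(d)d^{it}$. Only $q\le Z$ occur. Moreover, $\tilde\psi_U(\cdot,\nu)$ has total variation $\exp(O((\log X)^4))$, so the Mellin frequencies $|t|>Z$ contribute $o(1)$. The claim follows from \eqref{symb}, and we let $\delta\to0$. \qed

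\section{Short intervals and Proof of Proposition \ref{unif}}\label{S4}

It suffices to prove Proposition \ref{unif} along an arbitrary nonprincipal ultrafilter on a sequence $X\to\infty$. The uniformly bounded families of functions of $n$ form a commutative $C^*$-algebra with the state $\lim\E$. We may thus view them as functions on one probability space. By truncation, a family with bounded moments of all orders defines an element of every $L^r$, $r<\infty$.

Let $\cS_\theta\subseteq L^2$ be the closed span of the local nilsequences of length $\gg(\log X)^\theta$. Up to a small error, two of them can be placed on a common partition, and their product is then again a local nilsequence. So the projection $\Pi_\theta$ onto $\cS_\theta$ is a conditional expectation.

Put $[v]_H:=\E\|v(n+\cdot)\|_{U^{s+1}[H]}^{2^{s+1}}$, where $H\le(\log X)^{O(1)}$ tends to infinity. This quantity is continuous on $L^{2^{s+1}}$. The inverse theorem \cite{GTZ} says that a bounded function with large $U^{s+1}[H]$ norm correlates with a nilsequence of degree $s$ and bounded complexity. Conversely, such a correlation forces a large norm, even for functions bounded only in mean; see \cite[Corollary 11.6]{GT2} and \cite[Appendix C]{GTZ}. Applying these results interval by interval gives the following.
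\begin{itemize}
\item[(I)] If $v$ has all moments, $v\perp\cS_\theta$ and $H\ge(\log X)^\theta$, then $\lim[v]_H=0$.
\item[(II)] Let $\phi$ be a local nilsequence of length $\gg H$. For each $\delta>0$ there is $\delta'>0$ such that $\E|v|^2\le1$ and $[v]_H\le\delta'$ imply $|\E v\overline\phi|\le\delta+o(1)$.
\end{itemize}
For unbounded $v$ in (I), one approximates by $v'-\Pi_\theta v'$ with $v'$ bounded.

A positive measure $\mu$ on the primes in $[(\log X)^a,(\log X)^b]$, with $0<a<b$ fixed, is \emph{admissible} if it has mass $1+o(1)$ and $\mu(p)\ll1/p$. We define
\[
T_\mu\psi(n):=\sum_p\mu(p)\psi(pn),\qquad T_\mu^*\psi(n):=\sum_{p\mid n}p\mu(p)\psi(n/p).
\]
These operators are adjoint, and the $T_\mu$ commute. The function $T_\mu^*1$ has bounded moments of all orders. By H\"older's inequality, both operators are therefore continuous from $L^r$ to $L^{r'}$ for $r'<r$. The variance of $T^*_\mu1$ is at most $\max_pp\mu(p)+o(1)$, so for bounded $\psi$ we have
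\begin{equation}\label{TK}
\E\psi=\E T_\mu\psi+O\big(\|\psi\|_\infty(\max_pp\mu(p))^{1/2}\big)+o(1).
\end{equation}

Write $T=T_\mu$, and let $\theta_0\ge C_sb$ with $C_s$ large. Sampling the primes at random shows that $T\cS_\theta\subseteq\cS_{\theta-b}$. Lemma \ref{restr}, applied to $|\psi|^2$, shows that $T:\cS_{\theta_0}\to L^2$ is a contraction. We denote its adjoint by $S=\Pi_{\theta_0}T^*$.

\begin{lem}\label{lift}
We have $S\cS_\theta\subseteq\cS_{\theta+a}$ for $\theta\ge\theta_0$, and $TS=ST$ on $\cS_{\theta_0+b}$.
\end{lem}

\begin{proof}
We first show that, for $\theta\ge\theta_0$ and $\psi,\phi\in\cS_{\theta_0}$ with all moments,
\begin{equation}\label{key}
T^*\psi+\phi\perp\cS_\theta\quad\Longrightarrow\quad T^*T\psi+T\phi\perp\cS_{\theta-a}.
\end{equation}
Let $H=(\log X)^\theta$. Suppose for now that $\psi,\phi$ are arbitrary local nilsequences of length $\gg(\log X)^{\theta_0}$. Put $v:=T^*\psi+\phi$ and $v_q:=T^*(\psi(q\,\cdot))+\phi(q\,\cdot)$. We claim that
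\begin{equation}\label{inv}
\sum_q\mu(q)\,\big|[v]_H-[v_q]_{H/q}\big|=o(1).
\end{equation}

Up to $o(1)$, the quantity $[v]_H$ is an average over $(n,h)\in\Z^{s+2}$ of the product of the values $v(n+\omega\cdot h)$, $\omega\in\{0,1\}^{s+1}$, suitably conjugated. The weight is proportional to $(1-\|h\|_1/H)_+/n$. Expanding $v$ attaches to each $\omega$ a divisor $d_\omega$ of $n+\omega\cdot h$, which is $1$ or a prime. The total weight is $[T^*1+1]_H\ll1$. Terms with some $d_\omega=q$ are negligible both here and in $[v_q]_{H/q}$, by H\"older's inequality.

Cut $\Z^{s+2}$ into cubes of side $(\log X)^{\theta_0/2}$, and into residue classes modulo $\prod d_\omega$. On all but a proportion $o(1)$ of the pieces, the weight is almost constant and the product is one nilsequence on a fixed nilmanifold. By Lemma \ref{restr}, imposing $q\mid(n,h)$ changes its average by at most $\delta$, except for $O_\delta(1)$ primes $q$. The restricted sum is $[v_q]_{H/q}+o(1)$. Since $\max\mu(q)=o(1)$, this proves \eqref{inv}.

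Under the hypothesis of \eqref{key}, (I) gives $\lim[T^*\psi+\phi]_H=0$. We approximate $\psi,\phi$ in a high $L^r$ norm by local nilsequences, so that $[v]_H$ is as small as we please. By \eqref{inv} and (II), $v_q$ has small correlation with a given local nilsequence of length $\gg(\log X)^{\theta-a}$, on average over $q$. As $\sum_q\mu(q)v_q=T^*T\psi+T\phi$, we obtain \eqref{key}.

Now take $\psi=0$ and $\phi=\phi_0-\Pi_{\theta+a}\phi_0$, with $\phi_0\in\cS_{\theta_0}$ bounded. Then \eqref{key} gives $T\phi\perp\cS_\theta$, which is the first assertion. Next take a bounded $\psi\in\cS_{\theta_0+b}$ and $\phi=-S\psi$. Then \eqref{key} gives $ST\psi=\Pi_{\theta_0}TS\psi=TS\psi$, and the second assertion follows by density.
\end{proof}

\subsection*{Proof of Proposition \ref{unif}}
Fix a smooth probability density $\rho_0$ supported in $[0,1]$, and let $\rho=\rho_0*\rho_0$. Define measures on the primes by
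\[
\nu_t(p):=\rho_0(\log p-t)\frac{\log p}p,\qquad\nu'_t(p):=\rho(\log p-t)\frac{\log p}p .
\]
By \eqref{Z} and the explicit formula, there is $c>0$ such that, for $\chi$ modulo $q$,
\begin{equation}\label{EF}
\sum_p\nu_t(p)\chi(p)p^{i\tau}=\mathbf 1_{\chi=\chi_0}\int e^{i\tau(t+u)}\rho_0(u)\,du+O\big(e^{-ct}\log(q(2+|\tau|))\big).
\end{equation}
The same holds for $\nu_t'$ and $\rho$. This is our only use of \eqref{Z}.

Fix $A$ large in terms of $c$, and a large $B$. Let $t,t'$ be independent, with density $1/(t\log B)$ on $[AL,ABL]$. Let $\mu_1$ and $\mu_2$ be the means of $\nu_t$ and $\nu'_{t+t'}$. Both are admissible, and $p\mu_i(p)\ll1/\log B$. Put $D:=T_{\mu_2}-T_{\mu_1}^2$. We claim that
\begin{equation}\label{kill}
D\cS_\Theta=0\qquad\text{for }\Theta:=200s^2AB+1 .
\end{equation}

Given $t,t'$, put $P=e^{t+t'}$ and draw $K$ integers $d$ independently, as in \cite{AR}. With probability $1/2$, let $d$ be a prime drawn from $\nu'_{t+t'}$, and $c_d=1$. Otherwise let $d$ be the product of primes drawn from $\nu_t$ and $\nu_{t'}$, and $c_d=-1$. With probability $1-o(1)$ these integers are pairwise coprime and satisfy \eqref{symb}. The latter follows from \eqref{EF} and Hoeffding's inequality, with a union bound over $Z^{O(1)}$ characters and grid points. For a given bounded $\psi$, with probability $1-o(1)$ the function $2\cT\psi$ is also within $o(1)$ of its expectation in mean square. Proposition \ref{long} and integration over $t,t'$ now give \eqref{kill}.

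Let $\psi$ be a local nilsequence of length $\gg(\log X)^\theta$. Put $\theta_0=\theta/3$, $b=\theta_0/C_s$ and $a=b/B$. Let $\mu$ be the probability measure proportional to $1/p$ on $[(\log X)^a,(\log X)^b]$. We next show that
\begin{equation}\label{kill2}
DT_\mu\psi=0 .
\end{equation}
Take an integer $j\ge\Theta/a$. Given $\delta>0$, choose a polynomial $Q(x)=1-(1-x^j)^N$ with $\sqrt x\,|1-Q(x)|\le\delta$ on $[0,1]$. Write $\mu$ as a convex combination of admissible measures, each with exponents in an interval of length at most $\theta_0/\deg Q$. Let $T,S$ belong to one of them.

Since $ST$ is a positive contraction of $\cS_{\theta_0}$, we have $\|T\psi-TQ(ST)\psi\|_2\le\delta\|\psi\|_2$. For $m\le\deg Q$, Lemma \ref{lift} lets us move the factors $S$ in $(ST)^m\psi$ to the right. Indeed, every intermediate vector lies in $\cS_{\theta-\theta_0-b}\subseteq\cS_{\theta_0+b}$. Thus $TQ(ST)\psi$ is a linear combination of the vectors $T^{m+1}S^m\psi$ with $m\ge j$. We have $S^m\psi\in\cS_\Theta$, so $DT^{m+1}S^m\psi=T^{m+1}DS^m\psi=0$ by \eqref{kill}. Hence $\|DT_\mu\psi\|_1\le\delta\|D\|_{2\to1}\|\psi\|_2$, and \eqref{kill2} follows.

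Finally, we use $\Omega(pn)=\Omega(n)+1$ and apply \eqref{TK} repeatedly. This gives
\begin{align*}
\E\,g(\Omega+1)\psi&=\E\,g(\Omega+3)\,T_{\mu_2}T_\mu\psi+O((\log B)^{-1/2})+o(1),\\
\E\,g(\Omega)\psi&=\E\,g(\Omega+3)\,T_{\mu_1}^2T_\mu\psi+O((\log B)^{-1/2})+o(1).
\end{align*}
We subtract, use \eqref{kill2}, and let $B\to\infty$. Thus $f\perp\cS_\theta$, and (I) completes the proof. \qed

\section{Entropy estimates}\label{S5}

By translating $n$ and taking marginals, we may assume that $h_i=i$ and $k\ge2$. We first record what the sieve says about small primes.

\begin{lem}\label{sieve}
Fix a large integer $H$, and put $W=\prod_{p\le H}p$. Let $\omega^*(m)$ count the primes $H^3<p\le X^{1/H^3}$ dividing $m$. For large $X$, there are an event $\mathcal E$ of probability $1-O(1/H)$ and a probability measure $Q$ on $\Z^H$ such that
\[
\PP\big(\mathcal E,\ n\equiv r\ (\mathrm{mod}\ W),\ (\omega^*(n+j))_{j\le H}=\mathbf m\big)\le(1+O(1/H))\,Q(\mathbf m)/W
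\]
for all $r,\mathbf m$. Moreover, $Q(\mathbf m)\le(C/\sqrt L)^H$, the measure $Q$ is within $O(1/H)$ of $\pi^{\otimes H}$ in total variation, and $\E(\Omega-\omega^*)(n+j)\ll\log H$. All constants are absolute.
\end{lem}

\begin{proof}
Let $N$ be the product of the primes in the given range that divide $(n+1)\cdots(n+H)$. Let $\mathcal E$ be the event that $n>X^{1/H}$ and $N\le X^{1/4H}$. Its probability is as stated, since $\E\log N\ll H^{-2}\log X$. Let $Q$ be the law of a sum of independent vectors $\xi_p$, where $\xi_p$ equals each unit coordinate vector with probability $1/p$, and is zero otherwise.

Prescribing $r$ and the primes dividing each $n+j$ fixes $n$ modulo $WN$, and excludes $H$ classes modulo every other prime in the range. The fundamental lemma \cite[Lemma 6.3]{IK}, in dimension $H$ and with level $X^{1/4H}$, bounds this probability by $1+O(e^{O(H)-H^2/4})+o(1)$ times its value in the model. Summing gives the first claim.

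The characteristic function of $\xi_p$ has modulus at most $\exp(-\sum_j(1-\cos t_j)/p+O(H^2/p^2))$, which gives the bound for $Q(\mathbf m)$. Coupling $\xi_p$ with $H$ independent Poisson variables of mean $1/p$ costs $O(H^2/p^2)$. The remaining claims follow from $\sum1/p=L-O(\log H)$.
\end{proof}

\begin{prop}\label{product}
Assume \eqref{Z}. Uniformly for $g_i:\Z\to[-1,1]$, we have
\[
\E\prod_{i\le k}g_i(\Omega(n+i))=\prod_{i\le k}\sum_m\pi(m)g_i(m)+o(1).
\]
\end{prop}

\begin{proof}
Call the left-hand side $\mathcal C$. We first show that $\mathcal C=o(1)$ if some $g_i$ has the form $g(\cdot+1)-g$ with $g$ bounded. Put $f_i(n):=g_i(\Omega(n)-1)$. For primes $p\le\log X$ we have
\[
\mathcal C=\E\,p\mathbf 1_{p\mid n}\prod_if_i(n+ip)+o(1).
\]

Round the $f_i$ to multiples of $\delta$. For $P=2^j\le(\log X)^{1/10}$, let $\mathbf X_j$ list their values at $n+1,\dots,n+(2k+1)P$. Let $\mathbf Y_j$ list the residues of $n$ modulo the primes up to $P$, and $\mathbf Y_j'$ those modulo the primes in $(P,2P]$. Put $e_j:=\mathbb H(\mathbf X_j\mid\mathbf Y_j)/P\ll_\delta1$, where $\mathbb H$ denotes entropy. Up to $O(P/\log X)$ in total variation, the residues are uniform and the law of $n$ is invariant under shifts by $O(P)$. Subadditivity therefore gives, for the mutual information $\mathbb I$,
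\[
\mathbb I(\mathbf X_j;\mathbf Y_j')\le\mathbb I(\mathbf X_j;\mathbf Y'_j\mid\mathbf Y_j)+o(1)\le P(e_j-e_{j+1})+o(1).
\]
The sum of $1/j$ over $(\log X)^\theta\le P\le(\log X)^{1/10}$ is $\log(1/10\theta)+o(1)$. So, if $\theta=\theta(\delta)$ is small, some such $P$ has $\mathbb I(\mathbf X_j;\mathbf Y_j')\le\delta^2P/j$.

Consider
\[
\sum_{P<p\le2P}\frac1P\sum_{m\le P}(p\mathbf 1_{p\mid n+m}-1)\prod_if_i(n+m+ip).
\]
For fixed $\mathbf X_j$ and uniform $\mathbf Y_j'$, this is a sum of $\asymp P/j$ independent bounded variables of mean zero. By Hoeffding's lemma and the entropy inequality, its true mean is $O(\delta P/j)$. Thus $\mathcal C$ is within $O(\delta)+o(1)$ of the average of $\E\prod_if_i(n+ip)$ over $P<p\le2P$, where we now undo the rounding.

Let $W'=\prod_{p\le z}p$. The normalized von Mangoldt function on any reduced class modulo $W'$ tends to $1$ in the $U^k$ norm, as the length and then $z$ tend to infinity \cite{GT2,GT3,GTZ}. The generalized von Neumann inequality bounds the average of $u_0(d)\prod_iu_i(n+id)$ in terms of the $U^k$ norm of any one factor, if the others are bounded. Applied to $u_0$, it lets us replace the primes by the integers coprime to $W'$, at a cost $\delta$ for $z$ large (see \cite[Section 5]{TT}). Applied to the distinguished $f_i$, together with Proposition \ref{unif}, it shows that the new average is $o(1)$. Hence $\mathcal C=o(1)$.

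For general $g_i$, it follows that $\mathcal C$ changes by $o(1)$ if each $g_i$ is replaced by the average of $H$ consecutive translates, with $H$ fixed. The same is true of the right-hand side. The new functions are $2/H$-Lipschitz. By Lemma \ref{sieve}, we may replace $\Omega$ by $\omega^*$, and then the joint law by $\pi^{\otimes k}$, at a cost $O((\log H)/H)$. We conclude by letting $H\to\infty$.
\end{proof}

Product test functions do not control the total variation distance in general, since each $\Omega(n+i)$ takes about $\sqrt L$ values. The next result closes this gap. Let $\varphi$ be the density of the law of $(\Omega(n+i)+2)_{i\le k}$ with respect to $\pi^{\otimes k}$.

\begin{prop}\label{rank}
Let $\delta>0$ and $i\le k$. For large $X$, there is a partition of $\Z_{\ge0}$ into $O_\delta(1)$ cells such that $\varphi$ is within $\delta$, in $L^1(\pi^{\otimes k})$, of a function that depends on the $i$-th variable only through its cell.
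\end{prop}

\begin{proof}
Fix a large $H$. Put $\Lambda:=\log\log H$ and $c_j:=\Omega(n+j)$ for $j\le H$, and let $r$ be the residue of $n$ modulo $W$. Let $\PP'$ be $\PP$ conditioned on $\mathcal E$ and on
\[
\sum_j(c_j-\omega^*(n+j))\le H(\log H)^2,\qquad\sum_j(c_j-L)^2\le HL\Lambda .
\]
By Markov's inequality, $\PP'$ is within $O(1/\Lambda)$ of $\PP$. The first condition leaves $e^{O(H\Lambda)}$ possible vectors of differences. The second gives $\prod_j\pi(c_j)\ge L^{-H/2}e^{-O(H\Lambda)}$. By Lemma \ref{sieve}, the density of $(r,c_1,\dots,c_H)$ under $\PP'$, relative to the uniform measure times $\pi^{\otimes H}$, is thus at most $e^{O(H\Lambda)}$. So its relative entropy is $O(H\Lambda)$. For every ordering $\prec$ of $\{1,\dots,H\}$, the chain rule under $\PP'$ gives
\begin{equation}\label{total}
\sum_j\mathbb I\big(c_j;(c_{j'})_{j'\prec j}\mid r\big)\ll H\Lambda .
\end{equation}

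Let $d$ range over the products of two distinct primes in $(k,H^{1/4}]$, so that $\sum1/d\asymp\Lambda^2$. For $j\in[H/4,3H/4]$ with $d\mid r+j$, put $e(j,d):=\{j+(i'-i)d:i'\le k,\ i'\ne i\}$. For given $j$, these sets are disjoint. Let $J(r,j,d)$ be the least mutual information of $c_j$ and $c_{e(j,d)}$, given this value of $r$ and the variables $c_{\mathcal Z}$. Here $\mathcal Z$ ranges over the subsets of $\{1,\dots,H\}$ disjoint from $e(j,d)\cup\{j\}$.

In a random ordering, all of $e(j,d)$ precedes $j$ with probability $1/k$. We reveal the preceding sets one at a time. The chain rule and \eqref{total} give
\[
\E'\sum_{j,d}J(r,j,d)\ll H\Lambda .
\]
Now choose $d$ with probability proportional to $1/d$, and then $j$ uniformly among its allowed values. Each pair has probability $\ll1/(H\Lambda^2)$, so $J$ has mean $O(1/\Lambda)$.

Write $n+j=d(m+i)$. Then $c_{j+(i'-i)d}=\Omega(m+i')+2$, and the law of $m$ is within $O(1/\Lambda)$ of $\PP$. We condition on $r,j,d$ and $c_{\mathcal Z}$, for a minimizing $\mathcal Z$. By Pinsker's inequality, $\varphi$ is within $O(\Lambda^{-1/2})$ of a mixture of products $\alpha\otimes\beta$. Here $\alpha$ is a probability density in the $i$-th variable, and $\beta$ is one in the others. We fix $H$ so that this error is at most $\delta/4$.

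By the chain rule, the relative entropies of $\alpha$ and $\beta$ have mean $O(H\Lambda)$. We may therefore truncate both at a height $O_\delta(1)$, at a cost $\delta/4$. Random sampling then replaces the mixture by an average of $O_\delta(1)$ bounded products, at the same cost. Rounding the functions $\alpha$ that occur gives the partition.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Let $\Pi^{(i)}$ be the conditional expectation, in the $i$-th variable, onto the partition from Proposition \ref{rank}. These operators are commuting contractions of $L^1(\pi^{\otimes k})$, and $\|\varphi-\Pi^{(i)}\varphi\|_1\le2\delta$. Hence $\|\varphi-\Pi^{(1)}\cdots\Pi^{(k)}\varphi\|_1\le2k\delta$. Proposition \ref{product}, applied to the indicator functions of the translated cells, gives $\|\Pi^{(1)}\cdots\Pi^{(k)}\varphi-1\|_1=o(1)$. So $\|\varphi-1\|_1=o(1)$. The theorem follows, since $\pi$ is within $o(1)$ of its translate by $2$. \qed

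\subsection*{Proof of Corollaries \ref{cor1} and \ref{cor2}}
Both sides in Corollary \ref{cor1} equal $\int a\,d\pi^{\otimes k}+o(1)$, by Theorem \ref{main} and the local law for one integer. For Corollary \ref{cor2}, Theorem \ref{main} reduces the average to $\prod_i\sum_m\pi(m)F_i(\tau_i^mx_i)$. Since $\pi$ is asymptotically translation invariant, every weak limit of $\sum_m\pi(m)\delta_{\tau_i^mx_i}$ is $\tau_i$-invariant, and so equals $\mu_i$. \qed

\end{document}
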